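\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{term}[thm]{Terminology}
\newtheorem{notn}[thm]{Notation}
\newtheorem{obs}[thm]{Observation}
\newtheorem{recoll}[thm]{Recollection}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}

\title{Alexander's and Markov's theorems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

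\begin{abstract}
Braids are a standard way of presenting knots. By Alexander's theorem every link in 3-space can be wound around an axis, and Markov's theorem lists the moves that relate any two such presentations. Both theorems are known for surfaces in 4-space, through work of Viro and Kamada, and Kolay proved the first for 3-manifolds in 5-space. In this paper we prove them in every dimension. Every closed oriented piecewise linear $k$-manifold in $\R^n$, with $n\geq k+2$, is isotopic to a closed braid. Two locally flat closed braids of codimension two are isotopic if and only if they are related by braid isotopies and stabilizations. The method is phrased in terms of the meshes of Dorn and Douglas, which describe an embedded manifold by bundles of ordered stratified lines. We show that a link always lies on a mesh whose gaps stay open all the way to the axis, and we use these gaps to move all negatively oriented parts of the link across the axis at once.
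\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
\renewcommand{\thesubsection}{I.\arabic{subsection}}

A closed braid is a link that runs around an axis without turning back. Alexander showed that every oriented link in $\R^3$ can be put in this position \cite{Ale23}, and Markov determined when two closed braids present the same link \cite{Mar36,Bir74}. Together these results let one study links by means of braid groups.

The definition makes sense in all dimensions. The complement of a linear subspace of codimension $k+1$ in $\R^n$ is a product $S^k\times\R^{n-k}$. An oriented $k$-manifold in this complement is a closed braid if its projection to $S^k$ is an orientation-preserving branched covering. In codimension two, every link is known to have such a position when $k\leq 3$ \cite{Kam94a,Kol17}, and the question has been open for $k\geq4$. Markov's theorem is known for $k\leq2$ \cite{Kam94b,Kam02}.

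The difficulty lies in the multiple points of link diagrams. The classical proof cuts the wrongly oriented part of a link into small pieces, and throws each piece across the axis, either over or under everything else. At a triple point the middle sheet can go neither way. The diagram of a $k$-dimensional link has points of multiplicity up to $k+1$, and each throw creates new obstacles for the pieces that remain.

In this paper we avoid diagrams, and phrase our constructions in the language of Dorn and Douglas \cite{DD22}. They describe an embedded manifold by a tower of projections whose fibers are lines. Each stage is a `1-mesh bundle', in which the strata of every fiber are totally ordered, and it is these orders that carry the information. We will see that a well-chosen 1-mesh bundle tells all the pieces where to go simultaneously.

\subsection{Overview}

We work in the piecewise linear (PL) category. Let $\pi:\R^n\to\R^{k+1}$ be a coordinate projection, and call its kernel the \emph{axis}. An oriented $k$-simplex is \emph{positive} or \emph{negative} according to the sign of the determinant of its projected vertices.

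\begin{introdef}
A \emph{closed braid} is a closed oriented PL $k$-manifold in $\R^n$ all of whose $k$-simplices are positive.
\end{introdef}

\begin{introthm}[Alexander's theorem in every dimension]\label{intro:alex}
Let $k\geq1$ and $n\geq k+2$. Every closed oriented PL $k$-manifold in $\R^n$ is PL ambient isotopic to a closed braid.
\end{introthm}

\noindent This is proven as Theorem~\ref{thm:alex}. No local flatness is assumed, and the bound on the codimension is sharp. In particular, a closed oriented PL $k$-manifold embeds in $\R^{k+c}$, for $c\geq2$, exactly when it has a branched covering of $S^k$ that lifts to an embedding in $S^k\times\R^c$.

To outline the proof, suppose the axis is a line. The half-planes bounded by the axis, which we call \emph{pages}, meet a generic link in finite sets. We want to join each of these points to the axis by a segment in its page, so that no two segments cross, and so that the endpoint on the axis is constant on each simplex of some subdivision. The cones formed in this way are called \emph{fins}. Given fins, all negative simplices can be thrown along them at once.

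To find fins, we place the link on the sections of a mesh whose gaps \emph{flare}: from any point on the boundary of a gap, the segments toward a certain interval of the axis run inside the gap. Such a mesh is given by one explicit formula, a tropical determinant. A second mesh, obtained by sorting, orders the fins that share a gap.

The same tools compare different braidings. A \emph{stabilization} pushes a closed braid across a $(k+1)$-simplex that misses the axis, creating exactly one negative facet, and then throws that facet across the axis. It raises the degree of the covering by one. For $k=1$ this is Markov's move in its original polygonal form.

\begin{introthm}[Markov's theorem in every dimension]\label{intro:markov}
Let $k\geq1$. Two locally flat closed $k$-dimensional braids in $\R^{k+2}$ are PL ambient isotopic if and only if they are related by finitely many braid isotopies, stabilizations, and inverses of stabilizations.
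\end{introthm}

\noindent This is proven as Theorem~\ref{thm:markov}.

\paragraph{Disclaimer.} As in \cite{Kol17}, branched coverings are allowed to have arbitrary polyhedral branch sets. We do not claim that the coverings can be made simple or smooth. Theorem~\ref{intro:markov} is stated in terms of geometric moves, and we do not translate these into operations on braid monodromies.

\subsection{Related work}

\paragraph{Braids in higher dimensions.} Braided surfaces were introduced by Rudolph \cite{Rud83} and, in the closed case, by Viro. Alexander's theorem for surfaces in $\R^4$ was announced by Viro and proven by Kamada \cite{Kam94a}, who also proved Markov's theorem in that dimension \cite{Kam94b,Kam02}. Braided 3-manifolds were studied by Carter and Kamada \cite{CK15} and by Etnyre and Furukawa \cite{EF17}. The closest earlier work is that of Kolay \cite{Kol17}. He proved Theorem~\ref{intro:alex} for $n=k+2\leq5$, and more generally when $2n\geq3k+2$. We know of no earlier result outside that range, and of no Markov theorem for $k\geq3$.

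\paragraph{Methods.} Meshes are developed in \cite{DD21,DD22}; braiding is not considered there. We use the language of ordered 1-mesh bundles, but none of the classification theorems. The throw of a simplex across the axis is Alexander's move, in the form used by Kamada and Kolay. The plan of our proof of Markov's theorem is also traditional: one shows that a braiding procedure does not depend on its choices, and then tests it against elementary isotopies \cite{Bir74,LR97}. The formula for our flaring mesh is the tropical Cramer rule \cite{RST05}. Our way of passing between two systems of fins is similar in spirit to Hatcher's flow on arc complexes \cite{Hat91}.

\subsection{Outlook}

Theorem~\ref{intro:alex} gives every link a braid index, namely the least degree of a closed braid isotopic to it. Our construction spends one sheet on each negative simplex of a fine subdivision, and so is unlikely to come close to this minimum. It would also be useful to know which singularities of the branch set are unavoidable. That is the first step toward an algebraic form of Theorem~\ref{intro:markov}.

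\subsection{Reader's guide}

Section~\ref{sec:links} fixes terminology and collects facts about moves across simplices. Section~\ref{sec:mesh} constructs the meshes and proves Alexander's theorem; it needs only the definitions and observations of Section~\ref{sec:links}. Section~\ref{sec:markov} proves Markov's theorem. Apart from standard PL topology \cite{RS72}, the only result we quote is Recollection~\ref{rec:LR}.

\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

\section{Links, braids, and simplex moves}\label{sec:links}

We define closed braids and the moves between them. We also record two ways of factoring a move across a simplex into smaller moves.

\subsection{Closed braids}

\begin{conv}[Links]
Fix $k\geq1$ and $n\geq k+2$. Let $\pi:\R^n\to\R^{k+1}$ be the projection to the first $k+1$ coordinates; its kernel is the `axis'. Simplices are closed and linear, and $v*Y$ denotes the cone with vertex $v$ over $Y$. A `link' is a subpolyhedron $M\subset\R^n$ that is a closed oriented PL $k$-manifold. It is `locally flat' if $(\R^n,M)$ is locally PL homeomorphic to $(\R^n,\R^k)$. Two links are `isotopic' if a compactly supported PL homeomorphism of $\R^n$ takes one to the other, respecting their orientations. By the Alexander trick, this is the same as PL ambient isotopy.
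\end{conv}

\begin{term}[Dissections and bisections]
A `dissection' of a polyhedron is a finite set of $k$-simplices whose union is the polyhedron, no two of which overlap in a $k$-dimensional set. The simplices need not meet face to face. To `bisect' a simplex is to choose an interior point of an edge, and to pass to the two simplices obtained by replacing one endpoint of the edge with that point.
\end{term}

\begin{obs}[Refining by bisection]\label{obs:refine}
If a simplex is covered by finitely many compact polyhedra, then repeated bisection cuts it into simplices each of which lies in one of them. To see this, write the polyhedra as unions of convex polytopes in the simplex, and list the hyperplanes bounding those of full dimension. Take the hyperplanes one at a time, and keep bisecting edges that cross the hyperplane at their crossing points. This terminates, because both halves have fewer vertices off the hyperplane.
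\end{obs}

\begin{recoll}[Dissections are related by bisections]\label{rec:LR}
Any two dissections of a $k$-simplex are related by a finite sequence of steps, each of which bisects one simplex or undoes such a bisection. This is a special case of the main theorem of Ludwig and Reitzner \cite{LR06}.
\end{recoll}

\begin{defn}[Signs and closed braids]
The \textbf{determinant} of an oriented simplex $[x_0,\dots,x_k]$ is $\det(\pi x_0,\dots,\pi x_k)$. The simplex is \textbf{positive}, \textbf{negative}, or \textbf{vertical} if this is positive, negative, or zero. A link is \textbf{generic} if some (equivalently, every) dissection has no vertical simplices. It is a \textbf{closed braid} if all simplices of a dissection are positive.
\end{defn}

\noindent A non-vertical simplex misses the axis. For a closed braid, the map $x\mapsto\pi x/\|\pi x\|$ embeds each simplex in $S^k$ preserving orientation, so it is a branched covering. Note also that any finite set of $k$-simplices can be made non-vertical by an affine map arbitrarily close to the identity. We call this a `small affine motion'.

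\begin{obs}[Openness]\label{obs:open}
If the vertices of a finite simplicial complex in $\R^n$ are moved by sufficiently small amounts, the moved simplices form an isomorphic simplicial complex. Likewise, moving finitely many vertices of a triangulation of $\R^n$ by small amounts defines a compactly supported PL homeomorphism.
\end{obs}

\begin{defn}[Linear and braid isotopies]
A \textbf{linear isotopy} of a link is a continuous motion of the vertices of some triangulation, extended affinely over the simplices, that is an embedding at all times. It is a \textbf{braid isotopy} if the link is a closed braid at all times.
\end{defn}

\noindent Linearly isotopic links are isotopic. Indeed, over a short time the motion extends to $\R^n$, by Observation~\ref{obs:open} applied to a triangulation in which the link is a subcomplex.

\subsection{Simplex moves}

\begin{defn}[Simplex moves]
Let $\Delta$ be a $(k+1)$-simplex such that $\Delta\cap M$ is the union of some, but not all, of its facets. Call these the \textbf{old} facets, and the others the \textbf{new} facets. The \textbf{simplex move} across $\Delta$ replaces the disk formed by the old facets with the disk formed by the new facets, oriented so as to have the same boundary.
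\end{defn}

\noindent The sign of a facet always refers to its orientation in the link that contains it.

\begin{obs}[Simplex moves are linear isotopies]\label{obs:movelinear}
Let $\Sigma$ be the common boundary of the two disks. Let $a$ be the barycenter of the intersection of the old facets, and $a'$ that of the intersection of the new facets. Then the disks are $a*\Sigma$ and $a'*\Sigma$, and sliding the cone point from $a$ to $a'$ is a linear isotopy. The determinants of the moving simplices are affine functions of the cone point. Hence a simplex move from one closed braid to another is realized by a braid isotopy.
\end{obs}

\begin{notn}[Determinants in a simplex move]\label{not:det}
Let $x_0,\dots,x_{k+1}$ be the vertices of $\Delta$, and let $F_i$ be the facet opposite $x_i$. Orient $\partial\Delta$ so that it agrees with $M$ on the old facets, and let $r_i$ be the determinant of $F_i$ in this orientation. Thus an old facet $F_i$ has the sign of $r_i$, and a new one has the sign of $-r_i$. Cramer's rule gives $\sum_i r_i\,\pi x_i=0$. So, if no facet is vertical, $\Delta$ meets the axis exactly when all the $r_i$ have the same sign.

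For $i\neq j$ and a point $v$, let $F_{ij}(v)$ be the oriented simplex obtained from $F_i\subset\partial\Delta$ by replacing the vertex $x_j$ with $v$. As a set it is $v*(F_i\cap F_j)$. Its determinant is linear in $\pi v$. It equals $r_i$ at $v=x_j$, equals $-r_j$ at $v=x_i$, and vanishes at the other vertices. Therefore
\begin{equation}\label{eq:sign}
\det F_{ij}(v)=r_ir_j\,(t_j-t_i)\qquad\text{whenever}\qquad \pi v=\sum_l t_l\,r_l\,\pi x_l .
\end{equation}
\end{notn}

\begin{lem}[Bisecting a move]\label{lem:bisect}
Bisect $\Delta$ at a point $m$ of the edge $[x_i,x_j]$, and let $\Delta_i\supset F_i$ and $\Delta_j\supset F_j$ be the two halves. Unless $F_i$ is new and $F_j$ is old, the move across $\Delta$ factors as a move across $\Delta_i$ followed by a move across $\Delta_j$. The intermediate link contains the cut $\Delta_i\cap\Delta_j$, oriented as $F_{ij}(m)$. In particular, at least one of the two orders is always possible.
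\end{lem}

\begin{proof}
The facets of $\Delta_i$ are $F_i$, the cut, and halves of the facets $F_l$ for $l\neq i,j$. The facet $F_j$ meets $\Delta_i$ only in $F_i\cap F_j$, and by hypothesis $F_i$ is old whenever $F_j$ is. Hence $\Delta_i\cap M$ is the union of those facets of $\Delta_i$ that lie in old facets of $\Delta$. There is at least one of these, and the cut is not among them, so the first move is defined. As a new facet, the cut is oriented opposite to $\partial\Delta_i$, that is, as $F_{ij}(m)$.

The resulting link meets $\Delta_j$ in the cut together with those facets of $\Delta_j$ that lie in old facets of $\Delta$. Some facet of $\Delta_j$ is left over, because $F_j$ is new whenever $F_i$ is. So the second move is defined, and it removes the cut again.
\end{proof}

\begin{lem}[Coning a move]\label{lem:cone}
Let $v$ be either an interior point of $\Delta$, or a point outside the affine span of $\Delta$ with $(v*\Delta)\cap M\subset\Delta$. Number the facets so that the old ones come first. Then the move across $\Delta$ factors into moves across $v*F_0,\dots,v*F_{k+1}$, in this order. In the move across $v*F_l$, the facets $F_{il}(v)$ with $i<l$ are old, the facets $F_{lj}(v)$ with $j>l$ are new, and $F_l$ is old or new as it was for $\Delta$.
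\end{lem}

\begin{proof}
Under either hypothesis, the simplices $v*F_l$ form a simplicial complex that meets $M$ only in the old disk. By induction, before step $l$ the old disk has been replaced by the union of the old $F_j$ with $j\geq l$, the new $F_i$ with $i<l$, and the $F_{ij}(v)$ with $i<l\leq j$. This union contains the boundary of the old disk, and it meets $v*F_l$ in exactly the facets listed as old. Since the old facets of $\Delta$ come first, $v*F_l$ has at least one old facet and at least one new facet. So step $l$ is a simplex move, and it leads to the corresponding union for $l+1$.
\end{proof}

The next statement is classical in spirit (compare \cite{HZ64}). We include a proof because we need the simplices to be linear.

\begin{prop}[Simplex moves generate isotopy]\label{prop:generate}
Isotopic locally flat links are related by a finite sequence of simplex moves.
\end{prop}

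\begin{proof}
Write $\sim$ for the relation generated by simplex moves. PL homeomorphisms $g$ preserve this relation: by Observation~\ref{obs:refine} and Lemma~\ref{lem:bisect}, a move factors into moves across simplices on which $g$ is affine. Hence, for a fixed locally flat link $M$, the PL homeomorphisms $g$ with $g(M)\sim M$ form a group $G$.

Each point of $\R^n$ has a neighborhood $U$ that is disjoint from some link $M_U\sim M$. For a point of $M$, take a flat chart, and in the chart move across a simplex whose only old facet has the point in its interior. By the same bisection argument, this becomes a sequence of simplex moves in $\R^n$. If $g$ is supported in such a set $U$, then $g(M)\sim g(M_U)=M_U\sim M$, and so $g\in G$.

Choose a triangulation of $\R^n$ so fine that, for each vertex of a simplex meeting $M$, the star of the vertex lies in one of the sets $U$. Translate these finitely many vertices, one after another, by a short vector $e$, and let $g_j$ be the homeomorphism obtained after $j$ steps. Then $g_{j-1}^{-1}g_j$ is supported in the star of the $j$th vertex, and so lies in $G$. Thus $M+e\sim M$ for all short $e$. Since $\sim$ is invariant under translation, this holds for all $e$.

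Finally, let $g$ have compact support, and choose $e$ so that $M+e$ misses the support. Then $g(M)\sim g(M+e)=M+e\sim M$.
\end{proof}

\subsection{Throws and stabilizations}

\begin{defn}[Throws]
Let $\sigma=[x_0,\dots,x_k]$ be a negative simplex in a link. A point $v$ is a \textbf{throwing vertex} for $\sigma$ if $-\pi v$ is a linear combination of the $\pi x_i$ with positive coefficients. For such $v$, a simplex move across $v*\sigma$ whose only old facet is $\sigma$ is called a \textbf{throw} of $\sigma$.
\end{defn}

\noindent Replacing a vertex of $\sigma$ by $v$ multiplies the determinant by a negative number. So all the new facets of a throw, which make up $v*\partial\sigma$, are positive.

\begin{defn}[Stabilizations]
Let $B$ be a closed braid in $\R^{k+2}$. Perform a simplex move on $B$, across a simplex missing the axis, such that one new facet is negative and the others are positive. Then throw the negative facet. The resulting closed braid is a \textbf{stabilization} of $B$. The equivalence relation generated by braid isotopies and stabilizations is called \textbf{Markov equivalence}.
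\end{defn}

\section{Meshes and braiding}\label{sec:mesh}

We place a link on two kinds of meshes, the sorted and the flaring mesh. Together they provide a fin for every simplex, and Alexander's theorem follows.

\subsection{Pages and sorted meshes}

\begin{notn}[Page coordinates]
Choose a line $\ell$ through the origin and contained in the axis. Write $\R^n=W\times\R$ with $\ell=0\times\R$, and identify $\ell$ with $\R$. Let $|\cdot|$ be the maximum norm on $W$, and $S$ its unit sphere. To a point $(x,y)$ with $x\neq0$ assign the coordinates
\[
b=x/|x|\in S,\qquad p=1/|x|,\qquad q=y/|x| .
\]
This identifies $\R^n\setminus\ell$ with the part $p>0$ of $S\times\R^2$. The identification is piecewise projective, so compact polyhedra correspond to compact polyhedra. We call the planes $\{b\}\times\R^2$ `pages', and write $z=(p,q)$ for a point of a page.

The segment from $(x,y)$ to a point $w\in\ell$, with the endpoint $w$ removed, becomes the `ray of slope $w$'
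\[
z+t\,(1,w),\qquad t\geq0,
\]
in the page of $(x,y)$. The `open ray' omits $z$. Put $h_w(z)=q-wp$. Along a ray of slope $w'$, the function $h_w$ changes at the constant rate $w'-w$.
\end{notn}

\begin{conv}[Sheets]
Throughout this section, $X\subset\R^n$ is a union of $d$ non-vertical $k$-simplices. Each of them meets each page at most once, so it is the graph of a PL map on a subpolyhedron of $S$. We extend these maps arbitrarily to PL maps $z_1,\dots,z_d:S\to\R^2$. Every point of $X$ is then of the form $(b,z_j(b))$.
\end{conv}

\begin{term}[Meshes]
By a `mesh' over a polyhedron $P$ we mean a chain $\phi_1\leq\dots\leq\phi_d$ of PL functions $P\to\R$. Their graphs in $P\times\R$ are the `sections' of the mesh, and the regions below, between, and above them are its `gaps'. Once $P$ is suitably stratified, this is a 1-mesh bundle in the sense of \cite{DD22}. What matters for us is that the sections are ordered globally, although the sheets of $X$ are not.
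\end{term}

\begin{constr}[Sorted meshes and levels]\label{con:levels}
Fix $w\in\R$. For $b\in S$, let $\eta_1(b)\leq\dots\leq\eta_d(b)$ be the numbers $h_w(z_j(b))$ in increasing order. The functions $\eta_i$ are PL, and form the \textbf{sorted mesh} of slope $w$. The compact polyhedra $X\cap\{h_w=\eta_i\}$ cover $X$. So, after bisecting, we may assign to each simplex $\sigma$ of a dissection of $X$ an index $i$ such that $h_w=\eta_i$ on $\sigma$. We call it the \textbf{level} of $\sigma$. If $z\in\sigma$ and $z'\in\sigma'$ lie in the same page, then
\begin{equation}\label{eq:level}
\operatorname{level}(\sigma)\leq\operatorname{level}(\sigma')\quad\Longrightarrow\quad h_w(z)\leq h_w(z').
\end{equation}
\end{constr}

\subsection{Flaring meshes}

In a page, the sorted mesh corresponds to a family of parallel lines. Its gaps close up whenever two lines cross over one another, and so they cannot serve as routes to the axis. The following construction repairs this by giving every gap its own slope.

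\begin{prop}[Flaring meshes]\label{prop:flare}
Let $I\subset\ell$ be a nonempty open interval. There are closed polyhedra $C_0,\dots,C_d$ covering $S\times\R^2$, pairwise disjoint sets $U_s\subset C_s$, and pairwise disjoint nonempty open intervals $I_s\subset I$, such that:
\begin{enumerate}
\item[(a)] each $U_s$ is disjoint from $X$;
\item[(b)] every open ray that starts in $C_s$ and has slope in $I_s$ lies in $U_s$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $c_0<\dots<c_d$ in $I$. Let $I_s$ consist of the points of $I$ that are strictly closer to $c_s$ than to any other $c_r$. Define linear functions $\lambda_s(p,q)=2c_sq-c_s^2p$, and put
\[
u_s(b,z)=\lambda_s(z)+\max_{\nu}\ \sum_{j=1}^d\lambda_{\nu(j)}\bigl(z_j(b)\bigr),
\]
where $\nu$ runs over the bijections $\{1,\dots,d\}\to\{0,\dots,d\}\setminus\{s\}$. These functions are PL. Set
\[
C_s=\{u_s\geq u_r\text{ for all }r\},\qquad U_s=\{u_s>u_r\text{ for all }r\neq s\}.
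\]

For (a), let $z=z_j(b)$, and let $\nu$ attain the maximum in $u_s(b,z)$. Put $r=\nu(j)$, so that $r\neq s$. Changing the value of $\nu$ at $j$ from $r$ to $s$ gives a bijection onto $\{0,\dots,d\}\setminus\{r\}$. Using it in the definition of $u_r(b,z)$ produces the same total, since $z=z_j(b)$. So $u_r(b,z)\geq u_s(b,z)$, and $(b,z)\notin U_s$.

For (b), note that along a ray of slope $w$ the function $u_r$ changes at the rate $2c_rw-c_r^2=w^2-(w-c_r)^2$. For $w\in I_s$, this rate is strictly largest when $r=s$.
\end{proof}

\noindent For fixed $(b,p)$ the $u_s$ are affine in $q$, with slopes increasing in $s$. So the $U_s$ are the gaps of a mesh over $S\times\R$, and (a) says that $X$ lies on its sections. The function $\max_su_s$ is a tropical determinant with rows indexed by $z,z_1,\dots,z_d$, and (a) expresses that a matrix with two equal rows is singular.

\begin{eg}[A single sheet]
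If $d=1$, then in each page the mesh is the line through $z_1(b)$ of slope $(c_0+c_1)/2$. Its two gaps are half-planes. They correspond to the classical choice between throwing over and throwing under.
\end{eg}

\subsection{Fins}

\begin{defn}[Fin systems]
Consider a set of simplices in a dissection of $X$. A \textbf{fin system} on this set assigns to each member $\sigma$ an \textbf{apex} $w_\sigma\in\ell$, such that the \textbf{fin} $w_\sigma*\sigma$ meets $X$ only in $\sigma$, and two different fins meet only inside $X$. A \textbf{fin system for} a generic link is a fin system on the set of negative simplices of some dissection of the link.
\end{defn}

\begin{obs}[Perturbing and refining fins]\label{obs:fins}
Triangulate $X$ so that all simplices of the dissection are subcomplexes. The two conditions say that $X$, together with the cones on these subcomplexes, is a simplicial complex. By Observation~\ref{obs:open} there are disjoint open balls $N_\sigma\subset\R^n$, centered at the apexes, such that the conditions persist when each $w_\sigma$ is replaced by any point of $N_\sigma$. For small enough balls they also persist under small affine motions of $X$.

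Now dissect each $\sigma$ further, and give the pieces distinct apexes in $N_\sigma\cap\ell$. This is again a fin system, because $\sigma$ meets each page at most once, and rays of different slopes from one point meet only there. We call it a `refinement' of the original system.
\end{obs}

\begin{thm}[Existence of fins]\label{thm:fins}
For every nonempty open interval $I\subset\ell$, some dissection of $X$ has a fin system on all of its simplices with all apexes in $I$.
\end{thm}

\begin{proof}
Take $C_s$, $U_s$, and $I_s$ from Proposition~\ref{prop:flare}, and fix $c_s\in I_s$. By Observation~\ref{obs:refine} there is a dissection in which each simplex $\sigma$ lies in some $C_{s(\sigma)}$ and has a level in the sorted mesh of slope $c_{s(\sigma)}$. Choose distinct apexes $w_\sigma\in I_{s(\sigma)}$ so that, among simplices with the same $s(\sigma)$, a higher level receives a larger apex.

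Apart from its base and its apex, the fin of $\sigma$ is a union of open rays, and by (b) these lie in $U_{s(\sigma)}$. So by (a) the fin meets $X$ only in $\sigma$. Moreover, fins with different values of $s(\sigma)$ meet only inside $X$.

It remains to consider simplices $\sigma,\sigma'$ with $s(\sigma)=s(\sigma')=s$ and $w_\sigma<w_{\sigma'}$. Let $z\in\sigma$ and $z'\in\sigma'$ lie in one page. We must show that their open rays are disjoint. This is clear if $z=z'$, so assume $z\neq z'$.

For every $w\in I_s$ we have $h_w(z)\neq h_w(z')$. Otherwise one of the two points would lie on the open ray of slope $w$ from the other, contradicting (a) and (b). As $I_s$ is connected, the sign of $h_w(z')-h_w(z)$ is the same for all $w\in I_s$. By \eqref{eq:level} it is positive at $w=c_s$, and hence it is positive at $w=w_\sigma$. But $h_{w_\sigma}$ is constant along the ray from $z$, and increases along the ray from $z'$. So the two rays are disjoint.
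\end{proof}

\subsection{Alexander's theorem}

\begin{constr}[The closed braid of a fin system]\label{con:beta}
Let $\cF$ be a fin system for a generic link $M$. For each negative simplex $\sigma$, choose a throwing vertex $v_\sigma\in N_\sigma$. This is possible: since $\pi w_\sigma=0$, the throwing vertices in $N_\sigma$ form a convex set whose closure contains $w_\sigma$. The simplex $v_\sigma*\sigma$ meets $M$ only in $\sigma$, and it meets the other such simplices only inside $M$. So we can throw all the negative simplices, in any order. The result is a closed braid $\beta(\cF)$ that is isotopic to $M$. By convexity, it is independent of the throwing vertices up to braid isotopy.
\end{constr}

\begin{thm}[Alexander's theorem]\label{thm:alex}
Every link is isotopic to a closed braid.
\end{thm}

\begin{proof}
After a small affine motion, which is a linear isotopy, the link $M$ is generic. Apply Theorem~\ref{thm:fins} to $X=M$, keep the fins of the negative simplices, and apply Construction~\ref{con:beta}.
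\end{proof}

\begin{rmk}[Codimension one]
The hypothesis $n\geq k+2$ cannot be dropped. If $n=k+1$, the axis is a point. A connected closed hypersurface separates $\R^n$, so the signs of its simplices alternate along a generic ray from the origin. If all signs are positive, the covering has degree one. Thus only spheres can be braided in codimension one.
\end{rmk}

\section{Uniqueness of braidings}\label{sec:markov}

From now on $n=k+2$, so that $\ell$ is the whole axis. We show that the Markov class of $\beta(\cF)$ depends only on the link, and then that it is unchanged by simplex moves.

\subsection{Independence of the fins}

\begin{lem}[Splitting and swapping]\label{lem:swap}
Let $\cF$ and $\cF'$ be fin systems for $M$ that differ only in the apex of one simplex $\sigma$, which is $w$ in $\cF$ and $w'\neq w$ in $\cF'$. Bisect $\sigma$ into $\sigma_1$ and $\sigma_2$, and give these the apexes $w$ and $w'$ respectively. The result is a fin system $\cF''$, and $\beta(\cF)$, $\beta(\cF')$, and $\beta(\cF'')$ are Markov equivalent.
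\end{lem}

\begin{proof}
The cones $w*\sigma$ and $w'*\sigma$ meet only in $\sigma$, so $\cF''$ is a fin system. Choose throwing vertices $v$ for $\sigma_1$ and $v'$ for $\sigma_2$, close to $w$ and $w'$. Then $v$ is also a throwing vertex for $\sigma$, so we may assume that $\beta(\cF)$ contains the disk $v*\partial\sigma$.

The simplex $v*\sigma_2$ meets $\beta(\cF)$ in $v*(\sigma_2\cap\partial\sigma)$, which is a union of $k$ of its facets. It misses the axis, because $-\pi v$ lies in the interior of the cone spanned by $\pi\sigma_1$. The move across it turns $v*\partial\sigma$ into $(v*\partial\sigma_1)\cup\sigma_2$, in which only $\sigma_2$ is negative. Throwing $\sigma_2$ with vertex $v'$ gives $\beta(\cF'')$. So $\beta(\cF'')$ is a stabilization of $\beta(\cF)$. By symmetry it is also a stabilization of $\beta(\cF')$.
\end{proof}

\begin{prop}[Independence of the fin system]\label{prop:indep}
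Any two fin systems for a generic link give Markov equivalent closed braids.
\end{prop}

\begin{proof}
\emph{Step 1: Refinements.} Fix a fin system and one of its simplices $\sigma$. Every dissection of $\sigma$, with any choice of distinct apexes in $N_\sigma\cap\ell$, gives a fin system. By Lemma~\ref{lem:swap}, the Markov class is unchanged if we move one of these apexes to an unused point of $N_\sigma\cap\ell$, or if we bisect a piece and give one half an unused apex. By Recollection~\ref{rec:LR}, these steps and their inverses connect all the choices. Treating the simplices one at a time, we see that refining a fin system does not change the Markov class.

\emph{Step 2: Separated systems.} Suppose that, for some $w\in\ell$, all apexes of $\cF$ are smaller than $w$ and all apexes of $\cF'$ are larger than $w$. By Step 1 we may assume that the two systems use the same dissection, and that each simplex has a level in the sorted mesh of slope $w$. Go through the negative simplices in order of decreasing level, and switch each from its apex in $\cF$ to its apex in $\cF'$.

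We claim that every intermediate assignment is a fin system. Only a pair consisting of a switched simplex $\sigma'$ and an unswitched simplex $\sigma$ needs checking. If $z'\in\sigma'$ and $z\in\sigma$ lie in one page, then $h_w(z')\geq h_w(z)$ by \eqref{eq:level}. The function $h_w$ strictly increases along the ray from $z'$ and strictly decreases along the ray from $z$. So the open rays are disjoint, as claimed. By Lemma~\ref{lem:swap}, no switch changes the Markov class.

\emph{Step 3: The general case.} Given two fin systems, Theorem~\ref{thm:fins} provides a third whose apexes are larger than all of theirs. Apply Step 2 twice.
\end{proof}

\begin{notn}[The Markov class of a link]
For a generic link $M$, write $[M]$ for the Markov class of $\beta(\cF)$, where $\cF$ is any fin system for $M$.
\end{notn}

\begin{obs}[First properties]\label{obs:first}
A closed braid $B$ has no negative simplices, so $[B]$ is the Markov class of $B$ itself. A sufficiently small affine motion of $M$ does not change $[M]$. Indeed, by Observation~\ref{obs:fins} we may keep the same apexes and throwing vertices, and then $\beta(\cF)$ moves by a braid isotopy.
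\end{obs}

\subsection{Invariance under simplex moves}

A move across $\Delta$ need not be available after braiding, since fins may pass through $\Delta$. We prevent this by directing all fins away from the hyperplane spanned by $\Delta$.

\begin{lem}[Moves with at most one negative facet]\label{lem:one}
Let $M$ and $M'$ be generic links related by a move across $\Delta$. If at most one facet of $\Delta$ is negative, then $[M]=[M']$.
\end{lem}

\begin{proof}
Let $H$ be the hyperplane spanned by $\Delta$, and let $M_0$ be the closure of $M\setminus\Delta$. After a small affine motion, $H$ meets $\ell$ in exactly one point $w_0$.

\emph{Step 1: Fins that leave $H$.} Apply Theorem~\ref{thm:fins} twice to $X=M\cup\partial\Delta$, once with apexes above $w_0$ and once with apexes below $w_0$. Starting from the facets of $\Delta$ and a dissection of $M_0$, bisect until we have a dissection that refines both systems, and in which every simplex lies in a closed side of $H$. Choose such a side for each simplex, and take its apex from a refinement of the system whose apexes lie on that side. Apart from its base, each fin then lies in an open side of $H$. So we obtain a fin system on $X$ whose fins meet $H$ only in their bases. This last property persists when the apexes are replaced by nearby throwing vertices.

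Below, every link is a subset of $M_0\cup\Delta$ that contains $M_0$. We always throw the negative simplices of $M_0$ along these fins. Doing so does not interfere with moves inside $\Delta$.

\emph{Step 2: No negative facet.} The closed braids of $M$ and $M'$ are then related by the move across $\Delta$. By Observation~\ref{obs:movelinear} they are braid isotopic.

\emph{Step 3: One negative facet, and $\Delta$ meets the axis.} Let $\tau$ be the negative facet, and $o$ the opposite vertex. All the $r_i$ have the same sign, so the old facets have one sign and the new facets have the other. Reversing the move if necessary, we may assume that $\tau$ is the only old facet. The point $w_0$ is interior to $\Delta$, and $w_0*\tau$ is a fin for $\tau$ that completes our fins on $M_0$ to a fin system for $M$. Choose its throwing vertex on the segment from $w_0$ to $o$. Sliding this vertex along the segment to $o$ is a braid isotopy from the closed braid of $M$ to that of $M'$.

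\emph{Step 4: One negative facet, and $\Delta$ misses the axis.} Reversing the move if necessary, we may assume that the negative facet $\tau$ is new. In Step 1 it was cut by repeated bisection into pieces, each with a fin. The same bisections cut up $\Delta$. After a small affine motion, none of the cuts is vertical.

Consider the first bisection, at a point $m=\alpha x_i+\alpha'x_j$ of an edge of $\tau$, where $\alpha,\alpha'>0$. By Notation~\ref{not:det},
\[
\det F_{ij}(m)=\alpha'r_i-\alpha r_j=-\det F_{ji}(m).
\]
Name $i$ and $j$ so that this number is positive. Neither $F_i$ nor $F_j$ equals $\tau$, so both are positive. If $F_i$ were new and $F_j$ old, we would have $r_i<0<r_j$, and the number would be negative. Hence Lemma~\ref{lem:bisect} applies with $\Delta_i$ first, and the cut is positive in the intermediate link. Each of the two smaller moves therefore has exactly one negative facet, which is new and is a half of $\tau$.

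Repeat this for all the bisections. The move factors into moves each of which creates one piece of $\tau$ and has no other negative facet. Throw each piece along its fin as soon as it is created. This exhibits the closed braid of $M'$ as an iterated stabilization of the closed braid of $M$.
\end{proof}

To reduce a general move to moves of this kind, we need some room between $\Delta$ and the axis.

\begin{term}[Free moves]
A move of $M$ across $\Delta$ is `free' if there is a point $w\in\ell$, outside the affine span of $\Delta$, with $(w*\Delta)\cap M\subset\Delta$. By Observation~\ref{obs:open}, this inclusion persists under small motions of $w$ in $\R^n$, and under small affine motions of $M\cup\Delta$.
\end{term}

\begin{lem}[Reduction to free moves]\label{lem:free}
After a small affine motion, any simplex move between generic links factors into free moves between generic links.
\end{lem}

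\begin{proof}
Let $H$ and $M_0$ be as in the previous proof, and dissect $M_0$ into simplices $\sigma_1,\dots,\sigma_d$. The hyperplane $H$ does not contain $\ell$, since the facets of $\Delta$ are not vertical. Choose a set $E$ of $2d+1$ points in $\ell\setminus H$. For $w\in E$, let $H_{j,w}$ be the hyperplane spanned by $\sigma_j$ and $w$. As $\sigma_j$ is not vertical, for fixed $j$ these are distinct hyperplanes through the affine span $L_j$ of $\sigma_j$, which has codimension two.

Bisect $\Delta$ until each piece lies in a closed side of every $H_{j,w}$, and factor the move by Lemma~\ref{lem:bisect}. Let $\Delta'$ be a piece. For fixed $j$, it lies in a closed sector around $L_j$ between two consecutive hyperplanes. So it meets $H_{j,w}\setminus L_j$ for at most two points $w\in E$. Hence there is a $w\in E$ with $\Delta'\cap H_{j,w}\subset L_j$ for all $j$.

Suppose that for some $x\in\Delta'$ the segment $[x,w]$ meets $\sigma_j$ at a point other than $x$. That point is not $w$, so $x\in H_{j,w}$, and therefore $x\in L_j$. Then the whole segment lies in $L_j$. This is impossible, since $L_j$ misses the axis. Thus $w*\Delta'$ meets $M_0$ only inside $\Delta'$. It also meets $H$ only in $\Delta'$. All the intermediate links lie in $M_0\cup H$, so the move across $\Delta'$ is free.

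Finally, a small affine motion makes the intermediate links generic and keeps the moves free.
\end{proof}

\begin{prop}[Invariance under simplex moves]\label{prop:invariance}
If two generic links $M$ and $M'$ are related by a simplex move, then $[M]=[M']$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:free} and Observation~\ref{obs:first}, we may assume that the move across $\Delta$ is free, as witnessed by $w\in\ell$. Call a move \emph{one-sided} if its old facets all have the same sign, or its new facets all have the same sign. We apply Lemma~\ref{lem:cone} twice, using \eqref{eq:sign} to control the signs. The numbers $t_l$ will be distinct, so all the links that arise are generic.

\emph{Step 1: Reduction to one-sided moves.} Number the facets in four consecutive blocks, some of which may be empty, and choose numbers $t_l$ that vary within each block as follows.
\[
\begin{array}{c|cccc}
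\text{block}&1&2&3&4\\ \hline
\text{facets}&\text{old, negative}&\text{old, positive}&\text{new, positive}&\text{new, negative}\\
\text{sign of }r_l&-&+&-&+\\
t_l&\text{decreasing}&\text{increasing}&\text{increasing}&\text{decreasing}
\end{array}
\]
Require also that the values on different blocks satisfy
\[
t|_{\text{block }1}<t|_{\text{block }3}<0<t|_{\text{block }2}<t|_{\text{block }4}.
\]
The products $t_lr_l$ are positive, and we rescale so that they sum to $1$. Then $v=\sum_lt_lr_lx_l$ is an interior point of $\Delta$, and Lemma~\ref{lem:cone} factors the move into moves across the simplices $v*F_l$. By \eqref{eq:sign}, the move across $v*F_l$ has
\begin{itemize}
\item[--] only negative old facets, if $l$ is in block 1;
\item[--] only positive new facets, if $l$ is in block 2;
\item[--] only positive old facets, if $l$ is in block 3;
\item[--] only negative new facets, if $l$ is in block 4.
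\end{itemize}
So these moves are one-sided. They take place inside $\Delta$, and so they are free, with the same point $w$.

\emph{Step 2: One-sided moves.} Suppose now that the move across $\Delta$ is free and one-sided. We can then number the facets, old ones first, so that the sign of $r_l$ changes at most once. This divides the indices into at most two runs of constant sign. Choose $t_l$ increasing within each run, with all values on the second run smaller than all values on the first. Then
\[
r_ir_j\,(t_j-t_i)>0\qquad\text{for all }i<j.
\]
After scaling the $t_l$ by a small positive number, there is a point $v$ with $\pi v=\sum_lt_lr_l\,\pi x_l$ that is as close to $w$ as we like. Since the move is free, Lemma~\ref{lem:cone} applies to $v$. By \eqref{eq:sign}, all the simplices $F_{ij}(v)$ with $i<j$ are positive. So in the move across $v*F_l$, only the facet $F_l$ can be negative. By Lemma~\ref{lem:one}, none of these moves changes the Markov class.
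\end{proof}

\subsection{Markov's theorem}

\begin{thm}[Markov's theorem]\label{thm:markov}
Two locally flat closed braids in $\R^{k+2}$ are isotopic if and only if they are Markov equivalent.
\end{thm}

\begin{proof}
Braid isotopies and simplex moves are linear isotopies, so Markov equivalent closed braids are isotopic.

Conversely, let $B$ and $B'$ be isotopic locally flat closed braids. By Proposition~\ref{prop:generate} they are joined by a finite sequence of simplex moves. Apply one small affine motion to the whole sequence, so that all of its links become generic. By Observation~\ref{obs:first} this changes neither $[B]$ nor $[B']$. Proposition~\ref{prop:invariance} now gives $[B]=[B']$. Again by Observation~\ref{obs:first}, this says that $B$ and $B'$ are Markov equivalent.
\end{proof}

\end{document}
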